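# Adaptive Posterior Contraction of Gaussian Mixtures on Singular Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask what a Dirichlet process mixture of Gaussians learns when the data lie on an unknown low-dimensional set. The true distribution then has no density, the Kullback–Leibler theory of posterior contraction does not apply, and even consistency has been open. We prove that the standard location mixture with a common bandwidth attains the minimax rate in 1-Wasserstein distance, up to a logarithmic factor, over the distributions on any compact set with at least two points. For Minkowski dimension $\varrho$ the rate is $n^{-1/(\varrho\vee2)}$. The same prior adapts to additive Gaussian noise of any size in $[0,1]$. On a proper submanifold of dimension $d>2$, the exact rate is $(\log n/n)^{1/d}$. In contrast, the conjugate mixture with component-specific covariances is inconsistent for every bounded, compactly supported density on a proper affine subspace. The positive results rest on a covering bound for the Gaussian kernel restricted to the data, which yields an inequality for the posterior that holds sample by sample.

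## 1 Introduction

This paper concerns Bayesian estimation of a distribution whose support has much smaller dimension than the space in which it is observed. We work with the Dirichlet process (DP) location mixture

$$
X_1,\dots,X_n\mid f\ \overset{\rm iid}{\sim}\ f=\phi_\sigma*P,\qquad P\sim{\rm DP}(\alpha G),\qquad \sigma^{-2}\sim{\rm Ga}(a_0,b_0).\tag{1}
$$

Here $\phi_\sigma$ is the $N(0,\sigma^2I_D)$ density, $G$ is a nondegenerate Gaussian on $\mathbb R^D$, and $P$ and $\sigma$ are independent. All hyperparameters are fixed. The data are in fact drawn from a distribution $P_0$, which need not belong to the model.

When $P_0$ has a smooth density, such mixtures contract at nearly minimax Hellinger rates, with exponents that deteriorate as $D$ grows [10, 14, 20]. High-dimensional data are often thought to lie on a set of dimension $\varrho\ll D$. In that case every $f$ in (1) is at maximal Hellinger distance and infinite Kullback–Leibler (KL) divergence from $P_0$. There is also no KL projection to which the theory of misspecified models [13] could be applied. Does the posterior still approach $P_0$, and is its rate governed by $\varrho$? To our knowledge, neither question has been answered.

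Outside Bayesian statistics, the Wasserstein distance $W_1$ is the usual loss for singular distributions. The error of the empirical measure is controlled by covering numbers of the support [7, 24], and packing numbers give minimax lower bounds [21]. Faster rates are available for smooth densities [18], including densities on unknown manifolds [6]. Likelihood methods are harder to analyze. For deep generative models, [5] obtained rates for singular targets by perturbing the data with noise.

On the Bayesian side, the closest work is that of Berenfeld, Rosa and Rousseau [2]. They design location-scale priors for densities on a $\delta$-neighborhood of an unknown manifold, and their Hellinger rates are optimal when $\delta$ is not too small. The case $\delta=0$ is not covered. The Wasserstein results of [4] concern the real line and assume a KL condition. Those of [3] treat non-dominated models, such as a DP placed directly on the law of the observations.

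Our starting point is the work of Tang, Wu, Cheng and Dunson [23] on Gaussian process regression. Building on [11, 25], they use the fact that an ambient Gaussian kernel of width $\tau$, restricted to the data domain, has only polylogarithmically many degrees of freedom per ball in a $\tau$-cover of that domain. We use this idea to bound the marginal likelihood of (1) from below at all bandwidths at once. It follows that no posterior draw can be much improved by a mixture of narrower Gaussians, and this forces the draw to match the data at every scale. The results are as follows.

- For any sample, we bound the posterior distance to the empirical measure by an integral of the sample's covering numbers. The posterior is therefore minimax in $W_1$, up to logarithms, simultaneously over compact supports.
- We show that the integral can be truncated when $P_0$ is well approximated by Gaussian mixtures. This gives rates for noisy low-dimensional data at every noise level $\delta\in[0,1]$, and the exponent $(s+1)/(2s+D)\wedge1/2$ for $s$-smooth densities.
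- On manifolds of dimension $2<d<D$, we find the exact orders of the error, the bandwidth and the number of clusters.
- We prove that giving each component its own inverse-Wishart covariance can destroy even weak consistency.

Section 2 collects background. Section 3 treats general supports, Section 4 treats manifolds, and Section 5 discusses limitations. Proofs are in Appendices A and B, with two technical lemmas in Appendix C.

**Notations.** Constants $c,C>0$ may change between lines. They depend only on $D$, the prior and the constants in the assumptions. We write $a\lesssim b$ for $a\le Cb$, and $\vee,\wedge$ for maximum and minimum. A density is identified with its measure, and $\mu u=\int u\,d\mu$. All statements are for sufficiently large $n$.

## 2 Preliminaries

### 2.1 The Dirichlet process and the latent centers

The facts in this subsection can be found in [9]. Under the prior,

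$$P=\sum_jp_j\delta_{\vartheta_j},\qquad p_j=V_j\prod_{l<j}(1-V_l),$$

where all $V_j\sim{\rm Beta}(1,\alpha)$ and $\vartheta_j\sim G$ are independent. Put

$$L(g)=\sum_{i=1}^n\log g(X_i),\qquad m_n=\int e^{L(f)}\,d\Pi ,$$

where $\Pi$ is the prior. We denote the posterior by $\Pi_n$, its expectation by $E_n$, and expectation over the data by $E_0$.

Introduce centers $\theta_i\mid P\sim P$ with $X_i\sim N(\theta_i,\sigma^2I)$, and let $K$ be the number of distinct centers. Given the partition of $\{1,\dots,n\}$ formed by ties, the distinct centers are a priori i.i.d. from $G$. The posterior has three conditional laws that we will use.

**(D1)** Given $(P,\sigma)$, the $\theta_i$ are independent with laws $P(d\theta\mid X_i)=\phi_\sigma(X_i-\theta)P(d\theta)/f(X_i)$.

**(D2)** Given $(\theta_1,\dots,\theta_n,\sigma)$, we have $P=(1-U)B+UP'$ with $B=\sum_i\xi_i\delta_{\theta_i}$. Here $U\sim{\rm Beta}(\alpha,n)$, $\xi\sim{\rm Dir}(1,\dots,1)$ and $P'\sim{\rm DP}(\alpha G)$ are independent.

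**(D3)** Given $\sigma$ and the other centers, the law of $\theta_i$ is proportional to $\phi_\sigma(X_i-\theta)\,(\alpha G+\sum_{j\ne i}\delta_{\theta_j})(d\theta)$.

### 2.2 Wasserstein distance and covering numbers

For a signed measure $\eta$ of total mass zero, let $\|\eta\|_W$ be the supremum of $\eta\psi$ over 1-Lipschitz $\psi$. Thus $W_1(\mu,\nu)=\|\mu-\nu\|_W$. Convolution with a probability measure does not increase this norm. Talagrand's inequality [22] gives

$$W_1\big(\mu,N(\theta,s^2I)\big)^2\le2s^2\,{\rm KL}\big(\mu\,\|\,N(\theta,s^2I)\big).\tag{2}$$

Let $N(\tau,S)$ be the least number of closed Euclidean balls of radius $\tau$ that cover $S$. It satisfies the doubling bound $N(\tau/r,S)\le(3r)^DN(\tau,S)$ for $r\ge1$. We write $N_n(\tau)=N(\tau,\{X_1,\dots,X_n\})$, which is at most $n$, and $\mathbb P_n$ for the empirical measure.

## 3 Wasserstein contraction rates: general supports

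### 3.1 Definitions and assumptions

The posterior *contracts at rate* $r_n$ if $\Pi_n(W_1(f,P_0)>r_n)\to0$ in probability. Each result below uses only the conditions named in its statement.

**Assumption 1.**

(A1) *Bounded sample.* $\max_i|X_i|\le R$, where $1\le R\le A\sqrt{\log n}$.

(A2) *Sub-Gaussian law.* The $X_i$ are i.i.d. from $P_0$, which may depend on $n$, and $E_0\exp(|X_1|^2/A_0)\le2$.

(A3) *Low intrinsic dimension.* The set $\mathcal X$ lies in the unit ball, and for some $\varrho>0$ it satisfies $N(\tau,\mathcal X)\le C_{\mathcal X}\tau^{-\varrho}$ for $0<\tau\le1$.

**Example 3.1.** Within the unit ball, a compact $d$-dimensional submanifold satisfies (A3) with $\varrho=d$. A finite union of such manifolds, which may intersect, satisfies it with the largest of their dimensions. A general compact set satisfies it with any $\varrho$ above its upper Minkowski dimension.

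### 3.2 The prior cost of a bandwidth

The first lemma is the mixture counterpart of the covering bound in [23].

**Lemma 3.1.** *Under (A1), there is a constant $C_1$ such that, with*

$${\rm pen}(\tau)=C_1\big\{N_n(\tau)(\log n)^{D+1}+\tau^{-2}\big\},$$

*every $0<\tau\le n$ and every probability measure $\nu$ on $\mathbb R^D$ satisfy*

$$\log m_n\ge L(\phi_\tau*\nu)-{\rm pen}(\tau)+\log n .$$

Let $\Omega=\{e^{L(f)}\ge m_n/n\}$. Bayes' formula gives $\Pi_n(\Omega^c)\le1/n$. On $\Omega$,

$$L(\phi_\tau*\nu)-L(f)\le{\rm pen}(\tau)\qquad\text{for all }\nu\text{ and all }0<\tau\le n.\tag{3}$$

Because (3) is uniform, $\nu$ may be chosen to depend on both $f$ and the data. To use this freedom, define two laws for a pair $(\theta,z)$:

$$Q_\tau=P(d\theta)\,\phi_{\sqrt{\sigma^2+\tau^2}}(z-\theta)\,dz,\qquad 
\widehat Q_\tau=\frac1n\sum_iP(d\theta\mid X_i)\,\phi_\tau(z-X_i)\,dz .$$

Each describes a center together with an observation blurred at scale $\tau$. The observation comes from the fitted model under $Q_\tau$ and from the sample under $\widehat Q_\tau$.

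**Proposition 3.2.** *Under (A1), on $\Omega$ we have $\sigma\le3R$ and*

$${\rm KL}(\widehat Q_\tau\,\|\,Q_\tau)\le{\rm pen}(\tau/2)/n\qquad\text{for all }0<\tau\le\sigma.$$

This controls the scales below $\sigma$. The larger scales are controlled by (D1)–(D3).

### 3.3 Adaptive rates

**Theorem 3.3 (Fixed data).** *For every sample satisfying (A1),*

$$E_nW_1(f,\mathbb P_n)\le C(\log n)^{(D+1)/2}\int_0^R\sqrt{N_n(\tau)/n}\,d\tau .$$

Nothing is assumed here about how the sample was generated. By convexity, the bound also holds for the posterior mean $\hat f=E_nf$.

For i.i.d. data we compare the bound with the minimax risk when the support is known,

$$\mathcal R_n(\mathcal X)=\inf_{\hat P}\sup_{P_0(\mathcal X)=1}E_0W_1(\hat P,P_0).$$

**Corollary 3.4 (Minimax adaptation to the support).** *For every compact subset $\mathcal X$ of the unit ball with at least two points,*

$$
\sup_{P_0(\mathcal X)=1}E_0E_nW_1(f,P_0)\le C(\log n)^{\frac{D+1}2}\int_0^1\sqrt{\frac{N(\tau,\mathcal X)\wedge n}{n}}\,d\tau
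\le\frac{C'(\log n)^{\frac{D+3}2}}{\operatorname{diam}\mathcal X}\,\mathcal R_n(\mathcal X),
$$

*where $C,C'$ do not depend on $\mathcal X$. Under (A3), the integral is $O(n^{-1/\varrho})$ for $\varrho>2$, $O(n^{-1/2}\log n)$ for $\varrho=2$, and $O(n^{-1/2})$ for $\varrho<2$.*

The empirical measure also attains these rates. The next theorem shows that the posterior gains further when smoothing is useful. Put $\bar N(\tau)=E_0N_n(\tau)$ and

$$
\varepsilon_n^2=\inf_{0<\tau\le1,\ \nu}\Big\{{\rm KL}(P_0\,\|\,\phi_\tau*\nu)+\frac{\bar N(\tau)+\tau^{-2}}n\Big\},\qquad
I_n=\int_0^1\Big(\varepsilon_n\wedge\sqrt{\bar N(\tau)/n}\Big)d\tau .
$$

For singular $P_0$ we have $\varepsilon_n=\infty$, which is allowed.

**Theorem 3.5 (Random data).** *Under (A2), the posterior contracts at rate $(\log n)^{c_D}I_n$, where $c_D$ depends only on $D$.*

**Corollary 3.6.** *Up to a power of $\log n$, the posterior contracts at the following rates.*

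*(i) $n^{-1/(D\vee2)}$, for every $P_0$ satisfying (A2).*

*(ii) $n^{-1/2}(\delta\vee n^{-1/\varrho})^{-(\varrho/2-1)_+}$, if $P_0=\phi_\delta*\nu_0$, where $\nu_0$ is supported on a set satisfying (A3) and $\delta=\delta_n\in[0,1]$ is arbitrary.*

*(iii) $n^{-(s+1)/(2s+D)}\vee n^{-1/2}$, if (A2) holds and $\inf_\nu{\rm KL}(P_0\|\phi_\tau*\nu)\lesssim\tau^{2s}\log^2(1/\tau)$ as $\tau\to0$.*

In (ii), the rate is never slower than the noiseless one, and no lower bound on $\delta$ is needed. The approximation condition in (iii) is the usual consequence of $s$-Hölder smoothness with regular tails [14, 20]. The exponent in (iii) is the minimax $W_1$ exponent for $s$-smooth densities found in [18].

## 4 Sharp results for data on manifolds

### 4.1 Exact rate, bandwidth and number of clusters

**Assumption 2.** The $X_i$ are i.i.d. from $P_0$, whose support $\mathcal X$ lies in the unit ball. For some $2<d<D$,

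$$cr^d\le P_0(B(x,r))\le Cr^d\qquad(x\in\mathcal X,\ 0<r\le1).$$

This holds for any density bounded above and below on a closed $d$-dimensional submanifold. It also allows fractal supports with non-integer $d$.

**Theorem 4.1.** *Under Assumption 2, let $\sigma_n=(\log n/n)^{1/d}$. There is a constant $M$ such that the posterior probability that all three ratios*

$$\frac{\sigma}{\sigma_n},\qquad\frac{K}{n/\log n},\qquad\frac{W_1(f,P_0)}{\sigma_n}$$

*lie in $[1/M,M]$ tends to one in probability. Moreover, $W_1(\hat f,P_0)\ge\sigma_n/M$ with probability tending to one.*

Thus a logarithmic factor in Corollary 3.4 is unavoidable for this prior, and $\log K/\log(1/\sigma)$ estimates $d$ consistently. The theorem also shows that the posterior gains nothing from smoothness along an exact submanifold, unlike the estimator of [6].

### 4.2 Inconsistency with component-specific covariances

Now let $f=\int N(\mu,\Sigma)\,dP(\mu,\Sigma)$ with $P\sim{\rm DP}(\alpha G)$, as in [8, 17] but with fixed hyperparameters. Under $G$, the matrix $\Sigma$ is inverse-Wishart. The mean $\mu$ is either an independent nondegenerate Gaussian or conditionally $N(\mu_0,\Sigma/\lambda_0)$.

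**Theorem 4.2.** *Let the $X_i$ be i.i.d. from $P_0$, which has a bounded, compactly supported density on an affine subspace of dimension $1\le d<D$. There is a weak neighborhood $\mathcal U$ of $P_0$ such that $\Pi_n(f\in\mathcal U)\to0$ in probability.*

The uniform distribution on a segment in the plane is already an example. A cluster with $k$ points can shrink its variance normal to the subspace only to order $1/k$. The likelihood therefore rewards large clusters so strongly that one Gaussian keeps a fixed share of the mass.

## 5 Discussion

For Gaussian mixtures, convergence on singular data depends on how the covariances are modeled. A common isotropic bandwidth gives consistency at every sub-Gaussian distribution, whereas the more flexible conjugate model can fail.

**Limitations.** The logarithmic powers in Section 3 grow with $D$, and we do not claim that they are sharp. We prove no matching lower bound for the noisy model in Corollary 3.6(ii).

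**Other priors and losses.** Theorem 4.2 does not cover curved supports or random hyperparameters. A common non-isotropic covariance is also not treated, nor are the distances $W_p$ with $p>1$.

## References

1. L. Ambrosio, F. Stra and D. Trevisan. A PDE approach to a 2-dimensional matching problem. *Probab. Theory Related Fields*, 2019.
2. C. Berenfeld, P. Rosa and J. Rousseau. Estimating a density near an unknown manifold: a Bayesian nonparametric approach. arXiv:2205.15717.
3. F. Camerlenghi, E. Dolera, S. Favaro and E. Mainini. Wasserstein posterior contraction rates in non-dominated Bayesian nonparametric models. Preprint, 2022.
4. M. Chae, P. De Blasi and S. Walker. Posterior asymptotics in Wasserstein metrics on the real line. *Electron. J. Stat.*, 2021.
5. M. Chae, D. Kim, Y. Kim and L. Lin. A likelihood approach to nonparametric estimation of a singular distribution using deep generative models. *J. Mach. Learn. Res.*, 2023.
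6. V. Divol. Measure estimation on manifolds: an optimal transport approach. *Probab. Theory Related Fields*, 2022.
7. R. Dudley. The speed of mean Glivenko–Cantelli convergence. *Ann. Math. Statist.*, 1969.
8. M. Escobar and M. West. Bayesian density estimation and inference using mixtures. *J. Amer. Statist. Assoc.*, 1995.
9. S. Ghosal and A. van der Vaart. *Fundamentals of Nonparametric Bayesian Inference*. Cambridge, 2017.
10. S. Ghosal and A. van der Vaart. Posterior convergence rates of Dirichlet mixtures at smooth densities. *Ann. Statist.*, 2007.
11. T. Hamm and I. Steinwart. Adaptive learning rates for support vector machines working on data with low intrinsic dimension. *Ann. Statist.*, 2021.
12. Y. Han, J. Jiao and T. Weissman. Minimax estimation of discrete distributions under $\ell_1$ loss. *IEEE Trans. Inform. Theory*, 2015.
13. B. Kleijn and A. van der Vaart. Misspecification in infinite-dimensional Bayesian statistics. *Ann. Statist.*, 2006.
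14. W. Kruijer, J. Rousseau and A. van der Vaart. Adaptive Bayesian density estimation with location-scale mixtures. *Electron. J. Stat.*, 2010.
15. N. Laird. Nonparametric maximum likelihood estimation of a mixing distribution. *J. Amer. Statist. Assoc.*, 1978.
16. M. Ledoux. On optimal matching of Gaussian samples. *Zap. Nauchn. Sem. POMI*, 2017.
17. P. Müller, A. Erkanli and M. West. Bayesian curve fitting using multivariate normal mixtures. *Biometrika*, 1996.
18. J. Niles-Weed and Q. Berthet. Minimax estimation of smooth densities in Wasserstein distance. *Ann. Statist.*, 2022.
19. S. Saha and A. Guntuboyina. On the nonparametric maximum likelihood estimator for Gaussian location mixture densities with application to Gaussian denoising. *Ann. Statist.*, 2020.
20. W. Shen, S. Tokdar and S. Ghosal. Adaptive Bayesian multivariate density estimation with Dirichlet mixtures. *Biometrika*, 2013.
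21. S. Singh and B. Póczos. Minimax distribution estimation in Wasserstein distance. Preprint, 2018.
22. M. Talagrand. Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.*, 1996.
23. T. Tang, N. Wu, X. Cheng and D. Dunson. Adaptive Bayesian regression on data with low intrinsic dimensionality. arXiv:2407.09286.
24. J. Weed and F. Bach. Sharp asymptotic and finite-sample rates of convergence of empirical measures in Wasserstein distance. *Bernoulli*, 2019.
25. A. van der Vaart and H. van Zanten. Adaptive Bayesian estimation using a Gaussian random field with inverse Gamma bandwidth. *Ann. Statist.*, 2009.

## A Proofs in Section 3

### A.1 Proof of Lemma 3.1

Write $k_\theta(x)=\exp(-|x-\theta|^2/2\tau^2)$.

**Part I: Finite mixtures.** Suppose that $\nu=\sum_{j\le J}w_j\delta_{y_j}$ has $J\le n^2$ atoms in $B(0,R)$, and that $\int k_\theta(X_i)\,d\nu\ge n^{-2}/2$ for all $i$. We claim that

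$$\log m_n\ge L(\phi_\tau*\nu)-C(J\log n+\tau^{-2}).\tag{A.1}$$

Let $v_j=w_j/\sum_{l\ge j}w_l$ and consider the event

$$|V_j-v_j|\le n^{-3}/J,\quad|\vartheta_j-y_j|\le\tau n^{-3}\quad(j\le J),\qquad\tau\le\sigma\le(1+1/n)\tau .$$

Stick-breaking weights are the law of the first success in independent trials. Coupling the trials gives $\sum_j|p_j-w_j|\le2n^{-3}$. Also, $k_\theta$ is $\tau^{-1}$-Lipschitz in $\theta$. Hence, on this event,

$$f(X_i)\ge(1+1/n)^{-D}\phi_\tau(0)\Big(\int k_\theta(X_i)\,d\nu-3n^{-3}\Big)\ge(1-C/n)(\phi_\tau*\nu)(X_i).$$

The density of $G$ is at least $n^{-C}$ on $B(0,R+1)$. The event therefore has prior probability at least $n^{-CJ}(\tau\wedge1)^{DJ}e^{-C\tau^{-2}}$. If $\tau\ge n^{-2}$, the middle factor is absorbed by the first. Otherwise $J\log(1/\tau)\le\tau^{-2}$, and it is absorbed by the last. This proves (A.1).

**Part II: Reduction to few atoms.** We combine the local polynomial covering used in [23] with Carathéodory moment matching, a standard device for Gaussian mixtures [10, 19].

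Project $\nu$ onto $B(0,R)$, which does not decrease the likelihood. Then replace it by $(1-1/n)\nu+\mathbb P_n/n$. This loses at most 2 in log-likelihood and ensures $\int k_\theta(X_i)\,d\nu\ge n^{-2}$ for all $i$.

Cover the sample by $N_n(\tau)$ balls of radius $\tau$. For $x$ in a ball with center $z$, the entire function $\zeta\mapsto k_\theta(z+\zeta(x-z))$ has modulus at most $e^2$ on $|\zeta|\le2$, whatever $\theta$ is. By Cauchy's estimate, the degree-$q$ Taylor polynomial of $k_\theta$ at $z$ has error at most $e^22^{-q}$ on the ball. With $q=\lceil5\log n\rceil+3$, this error is at most $n^{-3}$.

The Taylor coefficients at all the centers form a continuous function of $\theta$ with at most $N_n(\tau)(q+1)^D$ coordinates. Carathéodory's theorem gives a probability measure $\nu'$ on $B(0,R)$ with the same integrals of these coefficients and with at most $N_n(\tau)(q+1)^D+1\le n^2$ atoms. Thus $|\int k_\theta(X_i)\,d(\nu-\nu')|\le2n^{-3}$, and $L(\phi_\tau*\nu')\ge L(\phi_\tau*\nu)-C$. Apply (A.1) to $\nu'$ and enlarge the constant. ∎

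### A.2 Proof of Proposition 3.2

Lemma 3.1 with $\tau=R$ and $\nu=\delta_0$ gives $m_n\ge(2\pi R^2)^{-nD/2}e^{-n}$. Therefore

$$e^{L(f)}/m_n\le(eR/\sigma)^{nD},\tag{A.2}$$

which implies $\sigma\le3R$ on $\Omega$.

Let $v(\theta,z)$ be bounded and measurable with $Q_\tau e^v=1$. Define the probability density

$$g(x)=\iint e^{v(\theta,z)}\phi_\sigma(x-\theta)\,\phi_\tau(z-x)\,dz\,P(d\theta).$$

As a function of $x$, the integrand is a multiple of an isotropic Gaussian density with variance $(\sigma^{-2}+\tau^{-2})^{-1}\ge\tau^2/2$. So $g=\phi_{\tau/2}*\nu$ for some probability measure $\nu$. By (3) and Jensen's inequality,

$${\rm pen}(\tau/2)\ge\sum_i\log\frac{g(X_i)}{f(X_i)}
=\sum_i\log\iint e^{v}\,\phi_\tau(z-X_i)\,dz\,P(d\theta\mid X_i)\ge n\,\widehat Q_\tau v .$$

By the Donsker–Varadhan formula, the supremum of $\widehat Q_\tau v$ over such $v$ is ${\rm KL}(\widehat Q_\tau\|Q_\tau)$. ∎

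### A.3 Proof of Theorem 3.3

Let $\widetilde P=n^{-1}\sum_iP(\cdot\mid X_i)$ be the $\theta$-marginal of $\widehat Q_\tau$. This is the EM update of $P$, whose fixed points are the self-consistent distributions of [15]. Part II shows that a posterior draw is nearly self-consistent.

**Part I: Scales up to $\sigma$.** Work on $\Omega$. Taking $z$-marginals in Proposition 3.2 and applying Pinsker's inequality gives

$$\|\phi_\tau*(f-\mathbb P_n)\|_1\le2\wedge\sqrt{2\,{\rm pen}(\tau/2)/n},\qquad0<\tau\le\sigma.\tag{A.3}$$

At $\tau=\sigma$, the chain rule gives

$$\int{\rm KL}\big(\widehat Q_\sigma(\cdot\mid\theta)\,\|\,N(\theta,2\sigma^2I)\big)\,\widetilde P(d\theta)\le{\rm pen}(\sigma/2)/n.$$

Apply (2) for each $\theta$ and integrate. This yields

$$W_1(\phi_\sigma*\mathbb P_n,\ \phi_{\sqrt2\sigma}*\widetilde P)\le2\sigma\sqrt{{\rm pen}(\sigma/2)/n}.\tag{A.4}$$

**Part II: Scales above $\sigma$.** Condition on a value $\sigma\le3R$, without restricting to $\Omega$. In (D3),

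$$\alpha\int e^{-|X_i-\theta|^2/2\sigma^2}\,dG\ge n^{-C}(\sigma\wedge1)^D.$$

Hence $\Pi_n(|\theta_i-X_i|>u\sigma\mid\sigma)\le n^C(\sigma\wedge1)^{-D}e^{-u^2/2}$. Put $\bar\sigma=\sigma\vee n^{-1}$. The function $v\mapsto v^De^{-u^2v^2/2}$ decreases on $v\ge1$ when $u^2\ge D$. After enlarging $C$, we obtain

$$\Pi_n(|\theta_i-X_i|>u\bar\sigma\mid\sigma)\le n^Ce^{-u^2/2},\qquad u>0.\tag{A.5}$$

Let $\Theta_n=n^{-1}\sum_i\delta_{\theta_i}$ and $\mu=E_n[\Theta_n\mid\sigma]$. By (D1) and (D2), both $\widetilde P$ and $B$ have conditional mean $\mu$. For bounded $u$, each of $(\Theta_n-\widetilde P)u$ and $(B-\Theta_n)u$ has conditional second moment at most $\mu(u^2)/n$. Lemma C.2 therefore applies to $\eta=B-\widetilde P$.

By (A.5), the moment condition of that lemma holds with $T=CR\sqrt{\log n}$. Moreover, $\mu$ puts mass at most $1/n$ farther than $C\bar\sigma\sqrt{\log n}$ from the sample. Thus

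$$S_\mu(\tau)\lesssim N_n(\tau)(\log n)^{D/2}\qquad(\tau\ge\bar\sigma/2).$$

Since $S_\mu\le n$, scales below $1/n$ contribute at most $C/n$. Finally, (D2) gives $E_n[W_1(P,B)\mid\sigma]\lesssim T/n$. Altogether,

$$E_n\big[\|\phi_{\sqrt2\sigma}*(P-\widetilde P)\|_W\mid\sigma\big]\lesssim(\log n)^{D/4}\int_{\sigma/2}^T\sqrt{N_n(\tau)/n}\,d\tau .$$

Now $\phi_{\sqrt2\sigma}*P=\phi_\sigma*f$, and $N_n(\tau)=1$ for $\tau\ge R$. Combining the last display with (A.4) and the doubling bound gives

$$E_n\big[W_1(\phi_\sigma*f,\phi_\sigma*\mathbb P_n)1_\Omega\mid\sigma\big]\lesssim(\log n)^{(D+1)/2}\int_{\sigma/2}^{3R}\sqrt{N_n(\tau)/n}\,d\tau.\tag{A.6}$$

**Part III: Conclusion.** Lemma C.1 gives

$$W_1(f,\mathbb P_n)\le W_1(\phi_\sigma*f,\phi_\sigma*\mathbb P_n)+2\sqrt D\int_0^\sigma\|\phi_\tau*(f-\mathbb P_n)\|_1\,d\tau .$$

On $\Omega$, insert (A.3) and (A.6). The term $\tau^{-2}$ in the penalty contributes at most $Cn^{-1/2}\log n$ to the integral, so the total has the claimed order.

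It remains to treat $\Omega^c$. We always have

$$W_1(f,\mathbb P_n)\le CR+\int|\theta|\,dP+\sqrt D(\sigma-3R)_+.$$

On $\Omega^c$, $d\Pi_n/d\Pi\le1/n$, so the first two terms contribute $O(R/n)$. By (A.2), $\Pi_n(\sigma>u)\le(eR/u)^{nD}$, so the third also contributes $O(R/n)$. ∎

### A.4 Proof of Corollary 3.4

Apply Theorem 3.3 with $R=1$, and Lemma C.2 with $\eta=\mathbb P_n-P_0$, $s=0$ and $T=1$. This gives the first inequality.

For the second we use the packing argument of [21]. Fix $\tau\le1$ and put $k=N(\tau,\mathcal X)\wedge n$. The set $\mathcal X$ contains $k$ points at mutual distances at least $\tau$. Distributions $p,q$ on these points satisfy $W_1(p,q)\ge\tau\|p-q\|_1/2$, and projecting an estimator onto such distributions at most doubles its loss.

For $2\le k\le n$, the minimax $\ell_1$ risk of a $k$-cell multinomial is at least $c\sqrt{k/n}$; see [12]. Hence $\mathcal R_n(\mathcal X)\ge c\tau\sqrt{k/n}$. Two points realizing the diameter give $\mathcal R_n(\mathcal X)\ge c\operatorname{diam}(\mathcal X)/\sqrt n$, which covers $k=1$.

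The integrand is therefore at most $C\mathcal R_n(\mathcal X)/(\tau\operatorname{diam}\mathcal X)$. Integrate this over $[1/n,1]$, and bound the remaining integral by $1/n$. The rates under (A3) follow by splitting the integral at $n^{-1/\varrho}$. ∎

### A.5 Proof of Theorem 3.5

Write $a\preceq b$ when $a\le C(\log n)^cb$ with $c$ depending only on $D$. By Markov's inequality, a bound of this kind in expectation holds with probability tending to one after one further logarithm.

With $R=\sqrt{3A_0\log n}$, condition (A1) fails with probability at most $2n^{-2}$. We restrict to the event on which it holds. Note that $I_n\ge n^{-1/2}$. By monotonicity, extending the integral that defines $I_n$ to $[0,3R]$ multiplies it by at most $3R$.

Let $M_n(\tau)$ count the occupied cubes of a grid of side $\tau$. Then $M_n(\tau)$ and $N_n(\tau)$ are comparable, and so are $S_{P_0}(\tau)$, $E_0M_n(\tau)$ and $\bar N(\tau)$.

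Put $\bar\varepsilon^2=\varepsilon_n^2(\log n)^{D+3}$. If $\bar\varepsilon>1$, then $\int_0^1\sqrt{\bar N/n}\preceq I_n$, and Theorem 3.3 with Lemma C.2 finishes the proof. Assume from now on that $\bar\varepsilon\le1$, so that $P_0$ has a density $f_0$.

**Part I: Total variation and the number of clusters.** This part follows the standard remaining-mass and testing arguments [9], with the sieve of [20].

Choose $(\tau,\nu)$ attaining $\varepsilon_n^2$ within a factor of two. We have

$$E_0\{L(f_0)-L(\phi_\tau*\nu)\}_+\le2n\varepsilon_n^2+1.$$

Apply Markov's inequality to this variable and to $N_n(\tau)$. Lemma 3.1 then gives $m_n\ge e^{L(f_0)-n\bar\varepsilon^2}$ with probability tending to one. By Fubini's theorem, any event in $(P,\sigma,\theta_1,\dots,\theta_n)$ of prior probability at most $e^{-2n\bar\varepsilon^2}$ has vanishing posterior probability.

Let $H=\lceil3n\bar\varepsilon^2\rceil$, so that $(\log n)^4\le H\le4n$. Under the prior, $K$ is a sum of independent Bernoulli variables with mean $O(\log n)$, and $-\log\sum_{j>H}p_j\sim{\rm Ga}(H,\alpha)$. Hence

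$$\Pi(K>H)+\Pi\Big(\sum_{j>H}p_j>1/n\Big)\le2(C\log n/H)^H\le e^{-H}.$$

The events $\{\sigma<1/n\}$ and $\{\max_{j\le H}|\vartheta_j|>n\}$ have prior probability at most $e^{-cn^2}$. We may discard these four events, as well as $\Omega^c$.

Discretizing $\sigma$ and the first $H$ weights and atoms covers the remaining densities by $e^{CH\log n}$ balls of $L^1$ radius $C/n$. Let $r=C'\bar\varepsilon\sqrt{\log n}$. For a ball with center $g$ and $\|g-f_0\|_1\ge r/2$, Hoeffding's inequality for $\mathbb P_n(g>f_0)$ gives a test with both errors at most $e^{-cnr^2}$. Taking the maximum of these tests, with $C'$ large, shows that $\Pi_n(\|f-f_0\|_1>r)\to0$ in probability.

By (A.5), we may also assume that every $X_i$ is within $C\sigma\sqrt{\log n}$ of one of the $K\le H$ centers. Thus, with posterior probability tending to one,

$$\|f-f_0\|_1\preceq\varepsilon_n,\qquad N_n(\sigma)\le H':=CH(\log n)^{D/2}\preceq n\varepsilon_n^2.\tag{A.7}$$

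**Part II: Three error terms.** Lemma C.1 bounds $W_1(f,P_0)$ by

$$2\sqrt D\int_0^\sigma\|\phi_\tau*(f-P_0)\|_1\,d\tau+W_1(\phi_\sigma*f,\phi_\sigma*\mathbb P_n)+\|\phi_\sigma*(\mathbb P_n-P_0)\|_W.$$

By (A.3), the integrand in the first term is at most

$$2\wedge r\wedge\Big\{\sqrt{2\,{\rm pen}(\tau/2)/n}+\|\phi_\tau*(\mathbb P_n-P_0)\|_1\Big\}.$$

By Lemma C.2 and Jensen's inequality, the integral of this bound over $[0,3R]$ has expectation $\preceq I_n$.

For the second term, the event $\{N_n(\sigma)\le H'\}$ depends only on $\sigma$ and the data. On this event we may replace $N_n(\tau)$ in (A.6) by $N_n(\tau)\wedge CH'$. The resulting bound has expectation $\preceq I_n$.

For the third term, fix a large constant $C''$ and define the nonrandom scale

$$h=\sup\{\tau:\bar N(\tau)>C''H'\},\qquad\sup\emptyset=0.$$

Since $\bar N(R)\le3$, we have $h\le R$. The occupancy indicators are negatively correlated, so ${\rm Var}\,M_n\le E_0M_n$. If $h>0$, Chebyshev's inequality gives $N_n(h/2)>H'$ with probability tending to one. Then (A.7) forces $\sigma>h/2$.

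In either case, the third term is at most $\|\phi_{h/2}*(\mathbb P_n-P_0)\|_W$. The doubling bound gives $\bar N(\tau)\lesssim H'$ for $\tau\ge h/4$. By Lemma C.2 with $T=R$, this norm has expectation $\preceq I_n$. ∎

### A.6 Proof of Corollary 3.6

Under (A2), $\bar N(\tau)\preceq\tau^{-D}\wedge n$, which gives (i).

Part (iii) follows from (i) when $D\le2$. For $D>2$, take $\tau_n=n^{-1/(2s+D)}$. Then $\varepsilon_n\preceq\tau_n^s$, and splitting $I_n$ at $\tau_n$ gives $I_n\preceq\tau_n^{s+1}$.

For (ii), all noise vectors have length at most $C\delta\sqrt{\log n}$ with probability at least $1-1/n$. Hence $\bar N(\tau)\preceq\tau^{-\varrho}$ for $\delta\le\tau\le1$. Put $\delta'=\delta\vee n^{-1/\varrho}$. The part of $I_n$ over $[\delta',1]$ has the stated order. If $\delta'>\delta$, the rest is at most $n^{-1/\varrho}$. If $\delta'=\delta$, the choice $(\tau,\nu)=(\delta,\nu_0)$ bounds the rest by

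$$\delta\varepsilon_n\preceq n^{-1/2}\delta^{1-(\varrho\vee2)/2}.\qquad∎$$

## B Proofs in Section 4

Throughout, $\gamma=D-d$.

### B.1 Proof of Theorem 4.1

Put $\Lambda_s=\prod_i\phi_s(X_i-\theta_i)$ and ${\rm RSS}=\sum_i|X_i-\theta_i|^2$. The posterior of $(\sigma,\theta_1,\dots,\theta_n)$ has density $\Lambda_\sigma/m_n$ with respect to the prior.

**Part I: Marginal likelihood bounds.** By Assumption 2, $\mathcal X$ contains a $\sigma_n$-net with $J\lesssim\sigma_n^{-d}=n/\log n$ points. Apply (A.1) with $\tau=\sigma_n$ and $\nu$ uniform on this net. This gives

$$m_n\ge e^{-Cn}\sigma_n^{-\gamma n}.\tag{B.1}$$

Summing over dyadic annuli shows that

$$\|\phi_s*P_0\|_\infty\le Cs^{-\gamma}\qquad(s>0).\tag{B.2}$$

Since $G$ has a bounded density, $\int(\phi_s*P_0)^l\,dG\le C^ls^{-\gamma(l-1)}$ for $l\ge1$. Multiplying over the blocks of a partition with $k$ blocks,

$$E_0E_\Pi[\Lambda_s\mid\text{partition}]\le C^ns^{-\gamma(n-k)}.\tag{B.3}$$

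The expected contribution of $\{K>(1-1/d)n\}$ to $m_n$ is therefore at most

$$C^nE_\Pi(1\vee\sigma^{-1})^{\gamma n/d}\le (C')^nn^{\gamma n/(2d)}.$$

By (B.1), this event has vanishing posterior probability.

**Part II: Residuals cannot be too small.** Put $s_k=k^{-1/d}$. Let $\mathcal E$ be the following event for the data: for every $k\le(1-1/d)n$ and every choice of centers with $k$ distinct values, ${\rm RSS}\ge c_1ns_k^2$. We claim that $\mathcal E$ has probability tending to one if $c_1$ is small.

Suppose that fewer than $n/(2d)$ residuals exceed $c's_k$. From each cluster that has one, select an observation whose residual is at most $c's_k$. Enlarge the selection to $k$ indices. At least $n/(2d)$ other observations then lie within $2c's_k$ of a selected one.

There are at most $4^n$ choices for the two index sets. By Assumption 2, each choice has probability at most $(C(c')^d)^{n/(2d)}$. For small $c'$, the total is at most $e^{-n}$. A union bound over $k$ proves the claim.

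**Part III: Bandwidth and number of clusters.** Fix $k\le(1-1/d)n$ and write $u=k\log n/n$ and $v=s_k/\sigma$. On $\mathcal E\cap\{K=k\}$, if $v>1$,

$$\Lambda_\sigma\le\Lambda_{s_k}\big\{v^De^{-c_1(v^2-1)/2}\big\}^n.$$

Use (B.3) at $s=s_k$ when $v>1$, and at $s=\sigma$ when $v\le1$. This gives

$$E_0E_\Pi[\Lambda_\sigma1_{\mathcal E}1_{K=k}\mid\sigma]\le C^nk^{\gamma(n-k)/d}\chi(v)^n,\qquad
\chi(v)=\begin{cases}v^{\gamma/d},&v\le1,\\ v^De^{-c_1(v^2-1)/2},&v>1.\end{cases}$$

We have $k\log k\ge n(u-1)/2$. Dividing by the lower bound (B.1), the right side becomes at most

$$\big\{C\,(ue^{-u/2})^{\gamma/d}\chi(v)\big\}^n.$$

Both $ue^{-u/2}$ and $\chi(v)$ are bounded and vanish at $0$ and $\infty$. So there is $M_1$ such that this expression is at most $e^{-n}$ unless $u,v\in[1/M_1,M_1]$. Summing over $k$ and integrating over $\sigma$ proves the assertions about $K$ and $\sigma$.

**Part IV: Upper bound on the error.** On $\{{\rm RSS}>M_2n\sigma^2\}$,

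$$\Lambda_\sigma\le2^{Dn/2}e^{-M_2n/4}\Lambda_{\sqrt2\sigma}.$$

Restrict to the range of $\sigma$ found in Part III and take $M_2$ large. Then (B.1) and (B.3) show that ${\rm RSS}\lesssim n\sigma_n^2$ with posterior probability tending to one. By (D2) and the Cauchy–Schwarz inequality,

$$W_1(f,P_0)\le\sqrt D\,\sigma+U\,W_1(P',B)+\Big({\rm RSS}\sum_i\xi_i^2\Big)^{1/2}+W_1\Big(\sum_i\xi_i\delta_{X_i},P_0\Big).$$

The second term is $O_P(1/n)$. In the third, $n\sum_i\xi_i^2\to2$ in probability. The weights $\xi$ are independent of the data and $E\sum_i\xi_i^2\le2/n$, so Lemma C.2 bounds the expectation of the last term by $Cn^{-1/d}=o(\sigma_n)$. This proves the upper bound.

**Part V: Lower bound on the error.** If $\operatorname{dist}(y,\mathcal X)\le r\le1$, then $P_0(B(y,2r))\ge cr^d$. By Fubini's theorem and (B.2), for every $\theta$,

$$\int_{\operatorname{dist}(y,\mathcal X)\le r}\phi_\sigma(y-\theta)\,dy\le Cr^{-d}\int_{|w|\le2r}(\phi_\sigma*P_0)(\theta-w)\,dw\le C(r/\sigma)^\gamma.$$

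Taking $r$ to be a small multiple of $\sigma\le1$ gives

$$W_1(f,P_0)\ge\int\operatorname{dist}(y,\mathcal X)f(y)\,dy\ge c\sigma.$$

Part III now gives the lower bound for $f$. The integral is nonnegative and linear in $f$, so the bound also holds for $\hat f$. ∎

### B.2 Proof of Theorem 4.2

Choose orthonormal coordinates in which the subspace is parallel to $\mathbb R^d\times\{0\}$. Put $\Sigma_n=I_d\oplus n^{-1}I_\gamma$, and fix $x_0$ in the support of $P_0$. Consider the set

$$\{(\mu,\Sigma):\ |\mu-x_0|\le n^{-1/2},\ \ \Sigma_n\le\Sigma\le2\Sigma_n\},$$

with matrices compared in the positive semidefinite order. On this set, the $N(\mu,\Sigma)$ density is at least $cn^{\gamma/2}$ throughout the support. The set contains a ball of radius $c/n$ on which $G$ has density at least $e^{-Cn}$. The partition with one block has prior probability at least $n^{-C}$. Hence

$$m_n\ge e^{-Cn}n^{\gamma n/2}.\tag{B.4}$$

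Integrating a Gaussian density over the subspace gives a value of the marginal density of the remaining $\gamma$ coordinates. Since $P_0$ has a bounded density, its integral of the $N(\mu,\Sigma)$ density is at most $C\|\Sigma^{-1}\|^{\gamma/2}$.

The Wishart law has exponential tails, so $\int\|\Sigma^{-1}\|^p\,dG\le(Cp)^p$ for $p\ge1/2$. A block of size $l$ therefore has expected marginal likelihood at most $C^ll^{\gamma l/2}$. Partitions whose blocks all have size at most $\beta n$ contribute at most $C^n(\beta n)^{\gamma n/2}$ to $m_n$ in expectation. By (B.4), their posterior probability vanishes when $\beta>0$ is small enough.

Thus, with posterior probability tending to one, some block has size $l>\beta n$. The weight of its atom has conditional law ${\rm Beta}(l,\alpha+n-l)$, with variance at most $1/n$. So the posterior concentrates on the set $\mathcal G$ of distributions that dominate $\beta/2$ times some Gaussian.

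It remains to show that $P_0$ is not in the weak closure of $\mathcal G$. If a sequence in $\mathcal G$ converged to $P_0$, the dominated Gaussians would be tight. A subsequence would converge to a possibly degenerate Gaussian $\Gamma$ with $(\beta/2)\Gamma\le P_0$. Compact support forces $\Gamma$ to be a point mass, whereas $P_0$ has no atoms. We may therefore take $\mathcal U$ to be the complement of the closure of $\mathcal G$. ∎

## C Technical lemmas

These lemmas are a version of the multiscale bound of [7, 24], written with the heat semigroup in the spirit of [1, 16]. We interpret $\phi_0*\eta$ as $\eta$.

**Lemma C.1.** *Let $\eta$ be a signed measure with total mass zero and finite first moment. For $0\le s\le t$,*

$$\|\phi_s*\eta\|_W\le\|\phi_t*\eta\|_W+2\sqrt D\int_{s/\sqrt2}^{t/\sqrt2}\|\phi_\tau*\eta\|_1\,d\tau.$$

*Proof.* For 1-Lipschitz $\psi$, the heat equation gives

$$\frac d{d\tau}(\phi_{\sqrt2\tau}*\eta)\psi=2\tau\int\Delta(\phi_\tau*\psi)\,(\phi_\tau*\eta).$$

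Also $\|\Delta(\phi_\tau*\psi)\|_\infty\le\int|\nabla\phi_\tau|\le\sqrt D/\tau$. Integrate in $\tau$ and take the supremum over $\psi$. ∎

For a probability measure $\mu$, let

$$S_\mu(\tau)=\sum_Q\{n\mu(Q)\wedge1\},$$

where $Q$ runs over a grid of cubes of side $\tau$. Then $1\le S_\mu\le n$.

**Lemma C.2.** *Let $\eta$ be a random signed measure of total mass zero. Suppose that $E|\eta|\le2\mu$ setwise and that $E(\eta u)^2\le4\mu(u^2)/n$ for all bounded $u$. Then*

$$E\|\phi_\tau*\eta\|_1\le C\sqrt{S_\mu(\tau)/n}.$$

*If also $\int|x|^{D+3}\,d\mu\le T^{D+3}$, then for $0\le s\le T$,*

$$E\|\phi_s*\eta\|_W\le C\int_{s/2}^T\sqrt{S_\mu(\tau)/n}\,d\tau .$$

*Proof.* For each cube $Q$, we have $\int\sup_{x\in Q}\phi_\tau(y-x)\,dy\le C$. The two hypotheses therefore give

$$E\|\phi_\tau*(1_Q\eta)\|_1\le C\big\{\mu(Q)\wedge\sqrt{\mu(Q)/n}\big\}=C\sqrt{\mu(Q)}\,\sqrt{\mu(Q)\wedge n^{-1}}.$$

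Summing over $Q$ with the Cauchy–Schwarz inequality proves the first claim.

For the second, put $w(y)=1+|y|/T$. Then

$$E\|\phi_T*\eta\|_W\le\frac2{\sqrt n}\int|y|\sqrt{\phi_T^2*\mu}\,dy
\le\frac{2T}{\sqrt n}\Big(\int w^{-D-1}\Big)^{1/2}\Big(\int w^{D+3}\,(\phi_T^2*\mu)\Big)^{1/2}\le\frac{CT}{\sqrt n}.$$

Apply Lemma C.1 with $t=T$. Since $S_\mu\ge1$, the term $CT/\sqrt n$ is absorbed by the integral. ∎
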